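\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage{tikz-cd}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bY}{{\overline{\mathcal{Y}}}}
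\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Mbar}{\overline{\mathscr{M}}}
\newcommand{\bt}{{\bm{t}}}
\newcommand{\bs}{{\bm{s}}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bbr}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\HCR}{H^*_{\mathrm{CR}}}
\newcommand{\Hc}{H^*_{\mathrm{CR,c}}}
\newcommand{\Hnar}{H^*_{\mathrm{CR,nar}}}
\newcommand{\Hamb}{H^*_{\mathrm{CR,amb}}}
\newcommand{\nar}{{\mathrm{nar}}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\ch}{\widetilde{\op{ch}}}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{im}

\title[Quantum Serre duality for arbitrary bundles]{Full quantum $D$-modules and quantum Serre duality for arbitrary vector bundles}
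\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cZ$ be the zero locus of a transverse section of a vector bundle $\cE$ on a smooth projective variety or Deligne--Mumford stack. We show that the total space of $\cE^\vee$ has a canonical partial compactification whose narrow quantum $D$-module is the entire quantum $D$-module of $\cZ$, up to a change of variables with nonzero Jacobian. The isomorphism includes the non-ambient classes and preserves pairings and integral structures. No convexity or other positivity is required of $\cE$. A companion result for the total space itself contains Shoemaker's narrow quantum Serre duality as a subquotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cX$ be a connected, smooth and proper Deligne--Mumford stack over $\CC$ with projective coarse space. Fix a vector bundle $\cE$ of rank $r\geq 1$ on $\cX$ and a section $s$ transverse to zero. These determine a zero locus, a total space, and a function on the total space:
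\[
\cZ:=\{s=0\},\qquad \cY:=\tot(\cE^\vee),\qquad W(x,p):=\br{p,s(x)}.
\]
They fit into the diagram
\[
\begin{tikzcd}
& \cY \ar[d,"\pi"] \ar[r,"W"] & \Aff\\
\cZ \ar[r,hookrightarrow,"j"] & \cX. &
\end{tikzcd}
\]
Quantum Serre duality compares the genus zero Gromov--Witten theories of $\cY$ and $\cZ$. Shoemaker \cite[Theorem 6.14]{Sh} formulated it as an isomorphism of quantum $D$-modules with integral structure,
\begin{equation}\label{e:sh}
QDM_\nar(\cY)\cong \bar f^*\,QDM_{\mathrm{amb}}(\cZ).
\end{equation}
Here $\bar f$ is a change of variables, the \emph{narrow} cohomology is the image of compactly supported cohomology in ordinary cohomology, and the \emph{ambient} cohomology is the image of $j^*$. His theorem assumes that $\cE$ is convex, that the pairing on ambient cohomology is nondegenerate, and that Chern characters span $\HCR(\cX)$.

\subsection{Earlier formulations}
The duality goes back to Givental \cite{Giv}. Coates--Givental \cite{CG} and Tseng \cite{Ts} proved an equivariant identity between two twisted theories of $\cX$. It holds for every bundle, and it yields information about $\cZ$ through the quantum Lefschetz theorem. Iritani, Mann and Mignon \cite{IMM} took the non-equivariant limit for convex bundles and stated the result in terms of quantum connections. The proof of \eqref{e:sh} follows this route as well.

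On an orbifold, convexity is restrictive, and quantum Lefschetz can fail for a positive line bundle \cite{CGIJJM}. Heath and Shoemaker \cite{HS} used quasimaps to prove a duality for weakly convex bundles on GIT quotients. Their statement concerns ambient classes and retains the nondegeneracy assumption. See \cite{Wa} for a related mirror theorem for non-convex complete intersections in toric stacks.

The pair $(\cY,W)$ is also known to compute invariants of $\cZ$ through stable maps with $p$-fields \cite{CL,CJW}; see \cite{CZ} for quantum operations on its critical cohomology. A $p$-field is a section of $\cE^\vee$ \emph{twisted by the canonical bundle of the curve}, so the $p$-field theorems do not describe the Gromov--Witten theory of $\cY$.

\subsection{Results}
There are three ways in which one would like to strengthen \eqref{e:sh}:
\begin{enumerate}
\item remove all hypotheses on $\cE$ and on the cohomology;
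\item replace the ambient cohomology by all of $\HCR(\cZ)$;
\item let the parameter of the quantum product range over all of $\HCR(\cZ)$.
\end{enumerate}
All three are achieved by compactifying the fibers of $W$. Let
\begin{equation}\label{e:Ybar}
\bY:=\big\{(x,[p:p_0],W)\in\PP(\cE^\vee\oplus\cO)\times\Aff \;\big|\; \br{p,s(x)}=Wp_0\big\},
\end{equation}
where $\PP$ denotes the bundle of lines. This is a smooth stack containing $\cY=\{p_0\ne0\}$. Its evaluation maps are always proper, so its narrow quantum $D$-module is defined even when that of $\cY$ is not. Let $k$ be the inclusion of $\cP:=\pi^{-1}(\cZ)\cap W^{-1}(0)$, and set
\[
\Phi(G):=k_*\pi^*(G\otimes\det\cE)[r],\qquad G\in D(\cZ).
\]

\begin{theo}[Theorems~\ref{t:nar} and~\ref{t:dom}]\label{t:A}
For every $(\cX,\cE,s)$ there are an isomorphism
\[
\bar\Delta:\Hnar(\bY)[z,z^{-1}]\to\HCR(\cZ)[z,z^{-1}]
\]
and an explicit change of variables $\bar f$ with the following properties.
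\begin{enumerate}
\item $\bar\Delta$ identifies $QDM_\nar(\bY)$ with $\bar f^*QDM(\cZ)$, including the pairings.
\item $\bar\Delta$ maps one integral structure onto the other. It sends the flat section of $\Phi(G)$ to that of $G$. For $F$ supported on $\cX$, it sends the flat section of $F$ to that of $j^*\pi_*F$.
\item The restriction $\bar f:\Hnar(\bY)\to\HCR(\cZ)$ has nonzero Jacobian determinant at the origin. Consequently the invariants of $\bY$ with narrow insertions determine all genus zero Gromov--Witten invariants of $\cZ$.
\end{enumerate}
\end{theo}

The determinant in (3) is an element of the Novikov ring, and is not a unit.

One can also keep the space $\cY$ and enlarge its state space. We define a quantum $D$-module $QDM(\cY,W)$ on the cohomology of the inertia stack of $\cY$ relative to $\{\re W<0\}$, using ordinary stable maps to $\cY$.

\begin{theo}[Theorem~\ref{t:W} and Corollary~\ref{c:amb}]\label{t:B}
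Suppose that the genus zero evaluation maps of $\cY$ are proper. Then there is an isomorphism
\[
QDM(\cY,W)\cong\bar f^*QDM(\cZ),
\]
compatible with pairings and with the functor $\Phi$. Along $\bar f$ the connection preserves the ambient cohomology, and $QDM_\nar(\cY)$ is the quotient of the ambient part by the radical of its pairing.
\end{theo}

The hypothesis of Theorem~\ref{t:B} is the one under which \cite{Sh} defines $QDM_\nar(\cY)$. For convex $\cE$ with nondegenerate ambient pairing, the last assertion is \eqref{e:sh}.

The proofs make no use of twisted theories. A rational curve with two distinguished points carries a canonical logarithmic form $\eta$, and $\eta\,dW$ defines a cosection in the sense of Kiem and Li \cite{KL}. We scale $\eta$ to infinity while deforming the target to the normal bundle of $\cX$. The limit is a curve in $\cZ$ with tails attached, and the tails sum to the change of variables. The scaled curves used here are adapted from Woodward's work on the quantum Kirwan map \cite{Wo,GSW}. The treatment of the limit adapts the deformation argument of Chang and Li \cite{CL}.

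\subsection{Applications}
Theorem~\ref{t:B} applies when $\cE$ is a sum of semiample line bundles, because $\cY$ is then proper over an affine variety. This covers all smooth complete intersections in weighted projective stacks, with their primitive and twisted classes.

Theorem~\ref{t:A} applies, for instance, to any smooth divisor, whatever its normal bundle. In that case $\bY$ is the blowup of $\cX\times\Aff$ along $\cZ\times 0$. For manifolds one should compare Iritani's theorem \cite{Ir2}, which finds the quantum $D$-module of the center as a summand of that of a projective blowup, over Laurent series in the inverse of the exceptional Novikov variable. Our isomorphism is defined over the Novikov ring itself, and it matches the fundamental solutions and the integral structures. In higher rank, \eqref{e:Ybar} is an instance of the Cayley trick, and $\Phi$ is, up to twist and shift, the functor studied by Orlov \cite{Or}.

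\section{Narrow cohomology and the superpotential}\label{s:coh}

This section identifies the state spaces. Throughout the paper $\cU$ denotes either $\cY$ or $\bY$. We write $i:\cX\to\cU$ for the zero section, and use $\pi$, $W$, $\cP$ and $\Phi$ in both cases. The group $\CC^*$ acts on $\cU$ by scaling $p$ and $W$.

Cohomology has complex coefficients. We identify the cohomology of the inertia stack $I\cU$ with that of its rigidification $\bar I\cU$, and write $I$ for the inversion. On a sector $\cX_\gamma$ we have $\cE=\bigoplus_{0\le f<1}\cE_{\gamma,f}$, where $\gamma$ acts on $\cE_{\gamma,f}$ by $e^{2\pi\ii f}$. Put
\[
r_\gamma:=\op{rk}\cE_{\gamma,0},\qquad \age_\gamma(\cE):=\sum_f f\op{rk}\cE_{\gamma,f},
\]
so that
\begin{equation}\label{e:age}
\age_\gamma(\cE)+\age_\gamma(\cE^\vee)=\age_\gamma(\cE)+\age_{\gamma^{-1}}(\cE)=r-r_\gamma .
\end{equation}
The part of $I\cY$ over $\cX_\gamma$ is $\tot(\cE_{\gamma,0}^\vee)$. The part $\cZ_\gamma$ of $I\cZ$ is cut out transversally by $s$, which restricts to a section of $\cE_{\gamma,0}$.

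\begin{lemma}\label{l:Ybar}
The stack $\bY$ is smooth, $W:\bY\to\Aff$ is proper, and the critical locus of $W$ on $\cU$ is $i(\cZ)$.
\end{lemma}
\begin{proof}
Properness is clear. On $\cY$, the equation $dW=0$ says that $s=0$ and $p\circ ds=0$. By transversality this is $i(\cZ)$. It follows that the hypersurface $\mathcal H=\{\br{p,s}=0\}\subset\PP(\cE^\vee)$ is smooth. The Cartier divisor $\{p_0=0\}\subset\bY$ is $\mathcal H\times\Aff$, on which $W$ is the projection. So $\bY$ is smooth along this divisor and $W$ has no critical point there.
\end{proof}

\subsection{Thimbles}
\begin{defi}
Let $\HCR(\cU,W):=H^*(I\cU,\{\re W<0\})$, graded with the usual age shift.
\end{defi}

Let $K$ be the compact set $I\cX$ if $\cU=\cY$, and $\{W=0\}\subset I\bY$ if $\cU=\bY$. Scaling shows that $\Hc(\cU)=H^*_K(I\cU)$. Enlarging supports gives maps
\[
\Hc(\cU)\xrightarrow{\ \phi_1\ }\HCR(\cU,W)\xrightarrow{\ \phi_2\ }\HCR(\cU).
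\]
The narrow cohomology $\Hnar(\cU)$ is the image of $\phi:=\phi_2\phi_1$.

Choose a Hermitian metric on $\cE$, and let $\bar s$ be the smooth section of $\cE^\vee$ dual to $s$. On the graph of $\pm\bar s$ we have $W=\pm|s|^2$. Fix $\delta>0$ so small that $\{|s|^2<\delta\}$ is a tubular neighborhood of $I\cZ$ in $I\cX$. Put $\cU_\delta:=\{|W|<\delta\}$ and
\[
\mathsf T_\pm:=\{p=\pm\bar s\}\subset I\cY\cap I\cU_\delta .
\]
These \emph{thimbles} are closed in $I\cU_\delta$ and retract onto $I\cZ$. Let $\tau_\pm$ be their Thom classes, that is, the pullbacks of the Thom class of $\cE^\vee_{\gamma,0}$ by $p\mp\bar s$. Each $a\in H^*(I\cZ)$ gives classes $\tau_\pm a\in H^*_{\mathsf T_\pm}(I\cU_\delta)$. By scaling, restriction to $\cU_\delta$ does not change $\HCR(\cU,W)$ or $\HCR(\cU)$. We may therefore regard $\tau_+a$ as an element of $\HCR(\cU,W)$.

For $\cU=\cY$, the first assertion below is the familiar dimensional reduction isomorphism; compare \cite[Appendix A]{Da}.

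\begin{lemma}\label{l:thom}
The map $a\mapsto\tau_+a$ is an isomorphism $H^*(I\cZ)\to\HCR(\cU,W)$. The restriction $\HCR(\bY,W)\to\HCR(\cY,W)$ is an isomorphism. In $\HCR(\cY,W)$ we have
\[
\phi_1(i_*b)=\tau_+j^*b,\qquad k_*\pi^*a=(-1)^{r_\gamma}\tau_+a
\]
for $b\in H^*(\cX_\gamma)$ and $a\in H^*(\cZ_\gamma)$.
\end{lemma}
\begin{proof}
The complement of $I\cY$ in $I\bY$ is $I\mathcal H\times\Aff$. Its cohomology relative to $\{\re W<0\}$ is zero, so the Gysin sequence proves the second assertion.

The map of pairs $\pi:(I\cY,\{\re W<0\})\to(I\cX,I\cX\setminus I\cZ)$ has convex fibers, and $-\bar s$ is a section of it. Thus pullback by $-\bar s$ identifies $\HCR(\cY,W)$ with $H^*_{I\cZ}(I\cX)$. The Thom classes of $\mathsf T_+$, $I\cX$ and $I\cP$ are defined by the sections $p-\bar s$, $p$ and $s$, which pull back to $-2\bar s$, $-\bar s$ and $s$. The last of these gives the Thom class of $I\cZ\subset I\cX$. The first two give $(-1)^{r_\gamma}$ times that class, because they differ from $s$ by antilinear isomorphisms. The remaining assertions follow from the Thom isomorphism.
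\end{proof}

\begin{defi}
Let $\Theta$ act on $H^*(\cZ_\gamma)$ by the scalar $e^{\pi\ii\age_\gamma(\cE)}$. Define $\Delta:\HCR(\cU,W)\to\HCR(\cZ)$ and $\bar\Delta$ by
\[
\Delta(\tau_+a):=\Theta a,\qquad \bar\Delta:=(2\pi\ii z)^r\Delta .
\]
\end{defi}
The same phase appears in \cite{HS}. The normal bundle of $\cZ$ in $\cU$ is $\cE\oplus\cE^\vee$, so \eqref{e:age} shows that $\Delta$ lowers the Chen--Ruan degree by $2r$.

\subsection{Pairings}
Let $e_1,e_2$ be proper maps from a stack $M$ to $I\cU$ or $\bar I\cU$, with $W\circ e_1=W\circ e_2$, and let $\mu$ be a Borel--Moore class on $M$. The function $W$ has opposite signs on the two thimbles. Hence $e_1^{-1}(\mathsf T_+)\cap e_2^{-1}(\mathsf T_-)$ is the compact set where both maps land in the inertia stack of $\cZ$. For $\alpha=\tau_+a$ and $\beta=\tau_+b$ we can therefore define
\begin{equation}\label{e:mu}
(\alpha,\beta)_\mu:=\int_\mu e_1^*(\tau_+a)\cup e_2^*(\tau_-b).
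\end{equation}

\begin{lemma}\label{l:adj}
For $\beta\in\Hc(\cU)$ we have $(\alpha,\phi_1\beta)_\mu=\int_\mu e_1^*(\phi_2\alpha)\cup e_2^*\beta$.
\end{lemma}
\begin{proof}
The set $e_1^{-1}(\mathsf T_+)\cap e_2^{-1}\{\re W\le0\}$ is still compact. So \eqref{e:mu} depends only on the image of $\tau_-b$ in cohomology with supports in $\{\re W\le 0\}$. If $\tau_+b=\phi_1\beta$, this image is the translate of $\phi_1\beta$ by $-1\in\CC^*$. The connected group $\CC^*$ acts trivially on $H^*_K(I\cU)$, so we may replace $\tau_-b$ by $\beta$. Since $e_2^{-1}(K)$ is compact, we may then forget the support of $\tau_+a$.
\end{proof}

Take $M=I\cU$, $e_1=\op{id}$, $e_2=I$ and $\mu=[I\cU]$. This defines a pairing $\br{-,-}^{\cU,W}$ on $\HCR(\cU,W)$. The proof of Lemma~\ref{l:thom} shows that $\tau_+\cup\tau_-=(-1)^{r_\gamma}[\cZ_\gamma]$. By \eqref{e:age},
\begin{equation}\label{e:pair}
\br{\alpha,\beta}^{\cU,W}=(-1)^r\br{\Delta\alpha,\Delta\beta}^\cZ .
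\end{equation}
In particular the pairing is nondegenerate. Recall from \cite{Sh} that the narrow pairing is $\br{\phi\alpha,\phi\beta}^\nar:=\int_{I\cU}\phi\alpha\cup I^*\beta$.

\begin{prop}\label{p:state}
We have $\ker\phi_2=(\im\phi_1)^\perp$, and $\phi_2$ maps the quotient of $\im\phi_1$ by its radical isometrically onto $\Hnar(\cU)$. Furthermore:
\begin{enumerate}
\item if $\cU=\cY$, then $\Delta(\im\phi_1)=\Hamb(\cZ)$;
\item if $\cU=\bY$, then $\phi_1$ is surjective, so that $\phi_2$ identifies $\HCR(\bY,W)$ with $\Hnar(\bY)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{l:adj} the maps $\phi_1$ and $\phi_2$ are adjoint, which gives the first statement. The map $i_*:\HCR(\cX)\to\Hc(\cY)$ is an isomorphism, so (1) follows from Lemma~\ref{l:thom}. For (2), observe that $\cP\subset\bY$ is proper. The classes $k_*\pi^*a$ thus have compact support, and they span $\HCR(\bY,W)$ by Lemma~\ref{l:thom}.
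\end{proof}

\section{Quantum $D$-modules}\label{s:qdm}

Here we fix conventions, following \cite{Ir1,Sh}, and define the quantum $D$-module of $(\cU,W)$. From now on we assume that the evaluation maps $ev_l:\Mbar_{0,n}(\cU,d)\to\bar I\cU$ are proper. Since $W$ is constant on each stable map, this is automatic for $\cU=\bY$.

\subsection{Quantum connections}
Let $\op{Eff}\subset H_2(\cU,\QQ)$ be the monoid of effective curve classes. Let $\Lambda$ be its monoid ring, with monomials $Q^d$, completed by an ample degree. It is an integral domain. We define the theory of $\cZ$ over $\Lambda$ by pushing curve classes forward. Write $\bt=\sum t^lT_l$ for the general class in $\HCR(\cU)$ or $\HCR(\cZ)$, where the variable $t^l$ has the parity of $T_l$.

Let $\square$ be $\cZ$, $\cU$ or $(\cU,W)$. Set
\[
\bbr{\alpha\psi^{a_1},\beta\psi^{a_2}}^\square(\bt):=\sum_{(n,d)\neq(0,0)}\frac{Q^d}{n!}\br{\alpha\psi^{a_1},\beta\psi^{a_2},\bt,\dots,\bt}^\square_{0,n+2,d}.
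\]
For $\square=\cU$ we require $\beta$ to have compact support. For $\square=(\cU,W)$ we take $\alpha,\beta\in\HCR(\cU,W)$ and $\bt\in\HCR(\cU)$. The invariant is then $(\alpha,\beta)_\mu$, with $e_l=ev_l$ and
\[
\mu=\psi_1^{a_1}\psi_2^{a_2}\prod_{l\ge3}ev_l^*\bt\cap[\Mbar_{0,n+2}(\cU,d)]^\vir .
\]
This bracket is graded symmetric, since $-1\in\CC^*$ exchanges the thimbles. The divisor equation holds for it by the usual proof, as the supports in \eqref{e:mu} pull back under forgetful maps.

In each case the quantum product and the operator $L^\square$ are defined by
\begin{align*}
\br{T\bullet_\bt\alpha,\beta}^\square&=\partial_T\bbr{\alpha,\beta}^\square(\bt),\\
\br{L^\square(\bt,z)\alpha,\beta}^\square&=\br{\alpha,\beta}^\square+\bbr{\alpha/(-z-\psi),\beta}^\square(\bt).
\end{align*}
Let $\Gr$ be half the Chen--Ruan degree, let $\rho$ be the first Chern class of the target, and let $\mathfrak E=\rho+(1-\Gr)\bt$ be the Euler field. The connection and the pairing are
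\begin{gather*}
\nabla_T=\partial_T+z^{-1}T\bullet_\bt,\qquad \nabla_z=\partial_z-z^{-2}\mathfrak E\bullet_\bt+z^{-1}\Gr,\\
S^\square(\alpha(z),\beta(z))=(2\pi\ii z)^{\dim\square}\br{\alpha(-z),\beta(z)}^\square .
\end{gather*}
For $\square=\cZ$ and $\square=(\cU,W)$, the state space tensored with $\Lambda[[\bt]][z,z^{-1}]$, together with $\nabla$ and $S$, is the quantum $D$-module $QDM(\square)$. The flatness of $QDM(\cU,W)$ will follow from Theorem~\ref{t:W}. The module $QDM_\nar(\cU)$ of \cite{Sh} is the restriction of the connection of $\cU$ to $\Hnar(\cU)$, with $S$ formed from the narrow pairing.

\begin{prop}\label{p:phi}
The map $\phi_2$ commutes with $\bullet_\bt$, $\nabla$ and $L$. The connection preserves $\ker\phi_2$ and $\im\phi_1$.
\end{prop}
\begin{proof}
The first claim is Lemma~\ref{l:adj}, applied to the spaces of stable maps. It implies that $\ker\phi_2$ is preserved. So is the graded subspace $\im\phi_1=(\ker\phi_2)^\perp$, because $T\bullet_\bt$ is self-adjoint.
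\end{proof}

\subsection{Integral structures}
For a bundle $F$, the class $\hat\Gamma(F)$ is given on the $\gamma$-sector by $\prod\Gamma(1-f+\theta)$, where $\theta$ runs over the Chern roots of the eigenbundles $F_{\gamma,f}$. Let $\hat\Gamma_\square$ be this class for the tangent bundle, and let $\deg_0$ be the unshifted degree. Following Iritani \cite{Ir1}, we attach to a bounded complex of coherent sheaves $F$ the section
\[
\bs^\square(F):=(2\pi\ii)^{-\dim\square}L^\square(\bt,z)z^{-\Gr}z^{\rho}\Big(\hat\Gamma_\square\cup(2\pi\ii)^{\deg_0/2}I^*\ch(F)\Big).
\]
Here $\ch$ is the orbifold Chern character and $\cup$ is the ordinary product on the inertia stack.

The integral structure of $QDM(\cZ)$ is the group of sections $\bs^\cZ(G)$, for $G\in D(\cZ)$. That of $QDM_\nar(\cU)$ is the group of sections $\bs^\cU(F)$, for $F$ with proper support. We do not require these groups to have full rank. For $\square=(\cU,W)$ we take $F$ exact off $W^{-1}(0)$ and use the localized Chern character \cite[Appendix 2]{Sh}, mapped to $\HCR(\cU,W)$. By Proposition~\ref{p:phi},
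\begin{equation}\label{e:sphi}
\phi_2\,\bs^{\cU,W}(F)=\bs^\cU(F).
\end{equation}

\section{Scaled maps}\label{s:scaled}

This section contains the geometric part of the argument. Let $\bbr{-,-}^\cZ_\cE$ be the double bracket of $\cZ$ in which each invariant of degree $d$ is multiplied by $e^{-\pi\ii c_1(\cE)\cdot d}$.

\begin{theo}\label{t:two}
There is an even series $\hat f(\bt)\in\HCR(\cZ)\otimes\Lambda[[\bt]]$, vanishing at $Q=\bt=0$, such that
\[
\bbr{\alpha\psi^{a_1},\beta\psi^{a_2}}^{\cU,W}(\bt)=(-1)^r\bbr{\Delta(\alpha)\psi^{a_1},\Delta(\beta)\psi^{a_2}}^\cZ_\cE(\hat f(\bt))
\]
for all $\alpha,\beta\in\HCR(\cU,W)$ and $a_1,a_2\geq0$.
\end{theo}

The two sides will be integrals over two fibers of a family. The facts we need about localized virtual classes are collected in \S~\ref{s:app}.

\subsection{Scaled curves}
Fix $(n,d)\ne(0,0)$. A \emph{weighted curve} is a genus zero prestable curve with an element of $\op{Eff}$ on each component. Let $\fM=\fM_{n+2,d}$ be the stack of weighted curves of total weight $d$ with markings $x_1,x_2,y_1,\dots,y_n$. It is \'etale over the stack of prestable curves \cite{Co}, and smooth curves are dense in it. Let $\fM^{st}$ be the open substack, of finite type, on which each component of weight zero has at least three special points. Every curve in $\fM$ carries a unique form $\eta\in H^0(\omega(x_1+x_2))$ with residues $1$ and $-1$ at $x_1$ and $x_2$.

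A \emph{scaling} is a section $[u:v]$ of $\PP(\omega_{\log}\oplus\cO)$. Equivalently, it is a line bundle $L$ with sections $u$ of $L\otimes\omega_{\log}$ and $v$ of $L$ that have no common zero. The stack of scaled weighted curves is representable, separated and locally of finite type over $\fM$. Call a component
\begin{itemize}
\item \emph{infinite} if $v$ vanishes on it;
\item \emph{null} if $u$ vanishes on it;
\item \emph{affine} if the form $u/v$ has a double pole at a special point and no other pole.
\end{itemize}
A scaled weighted curve is \emph{stable} if each component of weight zero has at least three special points, or is affine and has two.

\begin{defi}
Consider the locus of pairs (scaled curve, $\epsilon\in\Aff$) for which the curve is smooth, $\epsilon\ne0$ and $[u:v]=[\eta:\epsilon]$. Let $\fS$ be the stable part of its reduced closure.

Similarly, consider the locus of smooth scaled curves of weight $d$, with markings $q,y_1,\dots,y_n$, which are affine with pole at $q$. Let $\fA_{n,d}$ be the stable part of its reduced closure.
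\end{defi}

On both stacks $u(y_l)=0$, and on $\fA_{n,d}$ we have $v(q)=0$. Over $\epsilon\ne0$ the scaling $[\eta:\epsilon]$ is defined on every curve, so the fiber of $\fS$ is $\fM^{st}$.

A \emph{splitting} $\Gamma$ consists of an integer $m\geq0$ and decompositions
\[
d=d_0+\dots+d_m,\qquad\{1,\dots,n\}=J_1\sqcup\dots\sqcup J_m,
\]
such that $(m,d_0)\neq(0,0)$ and $(J_l,d_l)\neq(\emptyset,0)$ for $l\geq 1$. Put
\[
\fD_\Gamma:=\fM^{st}_{m+2,d_0}\times\prod_{l=1}^m\fA_{|J_l|,d_l}.
\]
Give the first curve the infinite scaling, and attach the others at its last $m$ markings along their points $q$. This defines a gluing map $gl$ on $\fD_\Gamma$.

\begin{prop}\label{p:curves}
Stabilization $\fS\to\fM^{st}\times\Aff$ is representable and proper. The gluing maps are finite maps to the fiber $\fS_0$ over $\epsilon=0$, and as cycles
\begin{equation}\label{e:div}
[\fS_0]=\sum_\Gamma\frac1{m!}\,gl_*[\fD_\Gamma].
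\end{equation}
\end{prop}
\begin{proof}
Take a weighted curve with smooth generic fiber over a discrete valuation ring, which we may extend as needed. Let $\epsilon$ have valuation $\nu$, with $0<\nu<\infty$. Give a node with equation $ab=t$ the length $\op{val}(t)$. The \emph{spine} of the special fiber is the chain of components from $x_1$ to $x_2$. The \emph{height} of a component is its distance from the spine.

On the generic fiber, $\eta=d\zeta/\zeta$ for a coordinate $\zeta$. A component of height $h>0$ has a coordinate $\zeta'$, with pole at its lower node, such that $\zeta=\zeta_0(1+t\zeta')$ and $\op{val}(t)=h$. There $\eta=t\,d\zeta'/(1+t\zeta')$. On the spine put $t=1$. It follows that $[\eta:\epsilon]$ is regular away from the markings $y_l$ and the nodes which lead upward from a component. At such a point it has the form $[ta:\epsilon]$ up to units, where $a$ is a local coordinate on the lower component. Therefore $[\eta:\epsilon]$ extends to a scaling if and only if
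\begin{itemize}
\item no node joins heights $h$ and $h'$ with $h<\nu<h'$, and
\item no $y_l$ lies at a height less than $\nu$.
\end{itemize}
The components of height less than, equal to and greater than $\nu$ are then infinite, affine and null respectively.

Every point of the closure with $\epsilon=0$ arises in this way. Hence stability on the closure says that $\omega_{\log}^2\otimes L$ has positive degree on components of weight zero, which is an open condition. Also no two affine components are adjacent. A point of $\fS$ is thus obtained from its stabilization by inserting at most one two-pointed affine component at each node and marking. Such a component has no automorphisms, so stabilization is representable and of finite type. It suffices to check the valuative criterion for families with generic point in the dense open locus of smooth curves with $\epsilon\ne0$. By the criterion above, such a family in $\fM^{st}$ has exactly one stable scaled model. It is obtained by inserting a component of height $\nu$ at each offending node and marking. This proves properness.

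The divisor $\fS_0$ has pure dimension $\dim\fM$. The locus in it with $e$ nodes and $m$ affine components has dimension at most $\dim\fM-e+m$. Each affine component has its own lower node, so $m\le e$. Equality holds only for a \emph{comb}, that is, a smooth infinite spine with $m$ affine components attached.

Let $B$ be a versal deformation of the curve underlying a comb, with node parameters $t_1,\dots,t_m$. Near the $l$th tooth, away from its node, $\eta$ is $t_l$ times a generator $\eta_l$ of $\omega$. So $[\eta:\epsilon]$ extends to a scaling over
\[
\{t_l=c_l\epsilon\text{ for all }l\}\subset B\times\Aff\times(\CC^*)^m .
\]
Conversely, $c_l$ is recovered from the scaling as the value of $u/(v\eta_l)$ along a section through the tooth. Hence this is a chart for $\fS$. It shows that every stable comb lies in $\fS$, and that $\epsilon$ vanishes to order one along the combs.

Combs are dense in the reduced stack $\fD_\Gamma$, so $gl$ lands in $\fS_0$. It is finite, because $\fD_\Gamma$ is closed in the base change to $\fS$ of the finite gluing map for weighted curves. The teeth of a comb have $m!$ orderings, which gives \eqref{e:div}.
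\end{proof}

The case $m=1$, $d_0=0$ shows that $\fA_{n,d}$ is representable and proper over $\fM^{st}_{n+1,d}$. The one exception is $\fA_{1,0}$, which is a point.

\subsection{The moduli space}
Let $\fS^{tw}$ be the stack of twisted curves $\cC$ whose coarse curve is an object of $\fS$. We bound the orders of the stacky points by the orders of the isotropy groups of $\cX$. The map $\fS^{tw}\to\fS$ is flat: in charts, it extracts a $b$th root of the parameter of each node of order $b$ \cite{Ol}.

Over the universal curve we form a target $\cV\to\cC$ by gluing
\[
\tot(\cE^\vee\boxtimes L^{-1})\to\cX\times\cC\qquad\text{and}\qquad\cU\times\{v\neq0\}
\]
along $\cY\times\{v\ne0\}$. The gluing is $p=vp'$, where $p'$ is the fiber coordinate on the first piece. This is the deformation of $\cU$ to the normal bundle of $\cX$, with parameter $v$. It is smooth over $\cC$ and affine over $\cU\times\cC$. Define
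\[
w:=u\br{p',s}=(u/v)\,W .
\]
Since $u(y_l)=0$, this is a morphism $\cV\to\omega_\cC(x_1+x_2)$. It vanishes on the zero section $\cX\times\cC\subset\cV$.

\begin{defi}
Let $\cM$ parametrize objects $\cC$ of $\fS^{tw}$ with a section $\varphi$ of $\cV$ such that
\begin{enumerate}
\item the induced map $\cC\to\cU$ is representable, and its degree on each component is the weight;
\item $\varphi$ maps $x_1$ and $x_2$ into the zero section.
\end{enumerate}
\end{defi}

This is the situation of \S~\ref{ss:sections}, with $\Sigma=x_1+x_2$. The base $\fB$ parametrizes objects of $\fS^{tw}$ together with representable maps of $x_1$ and $x_2$ to $\cX$. It is smooth over $\fS^{tw}$. By Lemma~\ref{l:Ybar}, the degeneracy locus $D\subset\cM$ consists of the sections which map $\{u\neq0\}$ into the copy of $\cZ\times\cC$ in the zero section. In particular $ev_1$ and $ev_2$ map $D$ to $\bar I\cZ$.

\begin{lemma}\label{l:proper}
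The stack $\cM$ is separated, Deligne--Mumford and of finite type, and $D$ is proper over $\Aff$.
\end{lemma}
\begin{proof}
Let $\cN$ parametrize objects of $\fS^{tw}$ with a map $g:\cC\to\cU$ as in (1), and let $U$ be the coarse space of $\cU$. The underlying coarse maps form the stack $\fS\times_{\fM^{st}}\Mbar_{0,n+2}(U,d)$. By Proposition~\ref{p:curves}, it is proper over $\Mbar_{0,n+2}(U,d)\times\Aff$. The representable twisted lifts of a family of coarse maps form a proper Deligne--Mumford stack over the base, by \cite[Theorem 1.4.1]{AV} applied to the graph. It follows that the stabilization map $\cN\to\Mbar_{0,n+2}(\cU,d)\times\Aff$ is proper. The map $\cM\to\cN$ is affine and of finite type, because $\cV\to\cU\times\cC$ is. This gives the first claim.

The locus in $\cN$ where $x_1$ maps to $\cZ$ is proper over $\Aff$, by our assumption on evaluation maps. So it is enough to show that $D\to\cN$ is proper. Take a family in $\cN$ over a discrete valuation ring, with a lift of its generic point to $D$. On $\{v\ne0\}$ the map $g$ is itself a section of $\cV$. On $\{u\neq0\}$ the generic fiber is schematically dense, so $g$ maps this open set to $\cZ$. There we use the section through $\cZ\times\cC\subset\cV$. The two sections agree on the generic fiber, and hence glue to the required lift.
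\end{proof}

We obtain a class $[\cM]_\loc$ on $D$, and classes $[\cM_\epsilon]_\loc$ on its fibers. For $a,b\in H^*(I\cZ)$, property (L1) of \S~\ref{ss:sections} shows that
\begin{equation}\label{e:int}
\int_{[\cM_\epsilon]_\loc}ev_1^*(a)\psi_1^{a_1}\,ev_2^*(b)\psi_2^{a_2}\prod_{l=1}^nev_{y_l}^*(\bt)
\end{equation}
does not depend on $\epsilon$.

\subsection{The general fiber}
\begin{prop}\label{p:one}
For $\epsilon=1$, the integral \eqref{e:int} equals
\[
\br{(\tau_+a)\psi^{a_1},(\tau_+b)\psi^{a_2},\bt,\dots,\bt}^{\cU,W}_{0,n+2,d}.
\]
\end{prop}
\begin{proof}
Write $\Mbar=\Mbar_{0,n+2}(\cU,d)$, and work on the open substack where $x_1$ and $x_2$ map to $\cY$. Let $N$ be the sum of the pullbacks of the bundles $\cE^\vee_{\gamma,0}$ by $ev_1$ and $ev_2$. It has the tautological section $\mathbf p=(p_1,p_2)$ and the cosection $\varsigma=(s_1,-s_2)$, where subscripts denote values at the two markings. We have
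\[
\varsigma(\mathbf p)=W\circ ev_1-W\circ ev_2=0.
\]
The stack $\cM_1$ is the zero locus of $\mathbf p$, and the inclusion $h:\cM_1\to\Mbar$ is virtually smooth with obstruction bundle $N$. Here $w=\eta W$. The cosection induced on $N$ is the sum of the residues of $\eta\,dW$, which is $\varsigma$ up to an irrelevant overall sign. By (L4), the class $[\cM_1]_\loc$ pushes forward to $h^!_\varsigma[\Mbar]^\vir$ on the compact locus $\{\mathbf p=0,\ \varsigma=0\}$.

Let $V\subset\Mbar$ be integral. Consider the closure in $N|_V\times\Aff$ of
\[
\{(\xi,\lambda)\mid\lambda\xi=\mathbf p,\ \lambda\neq0\}.
\]
Its fiber at $0$ is the normal cone of $V\cap\cM_1$ in $V$, and its fiber at $1$ is the graph of $\mathbf p$. On this closure $\varsigma(\xi)=0$ and $\lambda\xi=\mathbf p$. So $\xi-\bar\varsigma$ vanishes only where $\xi$, $\varsigma$ and $\mathbf p$ all vanish. Cap with the pullback of the Thom class by $\xi-\bar\varsigma$, and compare the two fibers. By \eqref{e:gysin},
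\[
h_\varsigma^![V]=(p_1-\bar s_1,\;p_2+\bar s_2)^*\op{Th}(N)\cap[V]=(ev_1^*\tau_+\cup ev_2^*\tau_-)\cap[V].
\]
Apply this to a cycle representing $[\Mbar]^\vir$.
\end{proof}

\subsection{The special fiber}
We first describe the two kinds of factor that occur at $\epsilon=0$.

Define $\cA_{n,d}$ in the same way as $\cM$, with $\fA_{n,d}$ in place of $\fS$. Condition (2) is replaced by the requirement that $\varphi(q)$ lie in $\tot(\cE^\vee|_\cZ\otimes L^{-1}|_q)$. The residue of $w$ vanishes there, so \S~\ref{ss:sections} applies with $\Sigma=q$. The degeneracy locus is proper by the proof of Lemma~\ref{l:proper}, and there is a map $ev_q:\cA_{n,d}\to\bar I\cZ$. Let $\mathbf b$ be the locally constant function on $\bar I\cZ$ that gives the order of $\gamma$. Set
\begin{equation}\label{e:fhat}
\hat f(\bt):=\sum_{(n,d)\ne(0,0)}\frac{Q^d}{n!}\,\Theta\,\mathbf b\,I_*{ev_q}_*\Big(\prod_{l=1}^nev_{y_l}^*(\bt)\cap[\cA_{n,d}]_\loc\Big).
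\end{equation}

Next let $\cR=\cR_{m+2,d_0}$ parametrize stable maps $g:\cC_0\to\cZ$, with $m+2$ markings and class $d_0$ in $\cU$, together with sections
\[
e\in H^0(g^*\cE),\qquad p\in H^0(g^*\cE^\vee\otimes\omega_{\cC_0}).
\]
Regard $p$ as a section of $g^*\cE^\vee\otimes\omega_{\log}$ that vanishes at the markings. Then \S~\ref{ss:sections} applies, with $w=\br{p,e}$ and with $\Sigma$ the union of all markings. The next lemma is the final step of the argument in \cite{CL}.

\begin{lemma}\label{l:R}
We have $[\cR]_\loc=(-1)^{\chi(g^*\cE)}[\Mbar_{0,m+2}(\cZ,d_0)]^\vir$.
\end{lemma}
\begin{proof}
The map $h:\cR\to\Mbar_{0,m+2}(\cZ,d_0)$ is virtually smooth. Its relative tangent complex is $R\Gamma(g^*\cE)\oplus R\Gamma(g^*\cE^\vee\otimes\omega)$, which has rank zero. The induced cosection is $(\dot e,\dot p)\mapsto\br{p,\dot e}+\br{\dot p,e}$. By Serre duality it vanishes exactly where $e=p=0$.

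By (L4) it suffices to compute $h^!_\sigma[V]$ for $V$ integral. For dimension reasons this is a multiple of $[V]$, so we may shrink $V$ until the cohomology sheaves are free. Then $\cR|_V$ is the vector bundle $H=H^0(g^*\cE)\oplus H^1(g^*\cE)^\vee$, its obstruction bundle is $H^\vee$, and the cosection is tautological. By \eqref{e:gysin}, the multiple is the degree of an antilinear isomorphism $H\to H^\vee$. This is $(-1)^{\op{rk}H}=(-1)^{\chi(g^*\cE)}$.
\end{proof}

Fix a splitting $\Gamma$ and orders $b=(b_1,\dots,b_m)$. Let $\fB_{\Gamma,b}$ be the stack of objects of $\fB$ over $\fD_\Gamma$ that are glued from twisted curves $\cC_0,\dots,\cC_m$ along gerbes of orders $b_l$, as in \cite[\S 5]{AGV}. Let $\cM_{\Gamma,b}$ be the base change of $\cM$ to it. The parameter of a coarse node is the $b_l$th power of the parameter of the twisted node. So the flat pullback of \eqref{e:div} and (L1) give
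\begin{equation}\label{e:zero}
[\cM_0]_\loc=\sum_{\Gamma,b}\frac{b_1\cdots b_m}{m!}\,gl_*[\cM_{\Gamma,b}]_\loc .
\end{equation}

\begin{prop}\label{p:split}
Let $\op{diag}$ be the diagonal of $(\bar I\cZ)^m$, composed with $I$ in the second factor. On the components where the nodes have orders $b$,
\[
[\cM_{\Gamma,b}]_\loc=\op{diag}^!\Big([\cR_{m+2,d_0}]_\loc\times\prod_{l=1}^m[\cA_{|J_l|,d_l}]_\loc\Big).
\]
\end{prop}
\begin{proof}
On $\cC_0$ we have $v=0$, and $u$ identifies $L^{-1}$ with $\omega_{\log}$. A section of $\cV$ over $\cC_0$ is therefore a map $g:\cC_0\to\cX$ with a section $p$ of $g^*\cE^\vee\otimes\omega_{\log}$, and $w=\br{p,s}$. Use (L3) to separate the $m$ nodes. We now deform the resulting data over a line with coordinate $\lambda$.

Put
\[
\cX_\lambda:=\{(x,e)\in\tot(\cE)\mid s(x)=\lambda e\}.
\]
By transversality this is a smooth family, with $\cX_1=\cX$ and $\cX_0=\tot(\cE|_\cZ)$. Over $\cC_0$, replace the target by the total space of $\cE^\vee\boxtimes\omega_{\log}$ on $\cX_\lambda\times\cC_0$, with $w=\br{p,e}$. Over $\cC_1,\dots,\cC_m$ keep $\cV$ and $w$.

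The new base parametrizes the glued curve, the number $\lambda$, and the following boundary values. At $x_1$ and $x_2$ we choose a representable map to $\cX_\lambda$ and prescribe $p=0$. At the $l$th nodal gerbe we choose a representable map $(x,e)$ to $\cX_\lambda$ and a section $p_l$ of $x^*\cE^\vee\otimes\omega_{\log}$. We then prescribe the values
\[
(x,e,\lambda p_l)\ \text{ on }\cC_0,\qquad (x,p_l)\ \text{ on }\cC_l .
\]
This base is smooth over the product of $\Aff$ with the stack of glued curves. Since $\br{\lambda p_l,e}=\br{p_l,s(x)}$, the residues on the two branches cancel. Thus \S~\ref{ss:sections} applies to the family. Its fiber at $\lambda=1$ is $\cM_{\Gamma,b}$.

The function $\br{p,e}$ is critical exactly where $e=p=0$, because $ds$ is surjective along $\cZ$. Criticality on $\cC_l$ forces $p_l=0$. On the locus where $e$, $p$ and all $p_l$ vanish, no equation involves $\lambda$. So the degeneracy locus of the family is the product of $\Aff$ with that of $\cM_{\Gamma,b}$. By (L1), we may compute the class at $\lambda=0$.

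At $\lambda=0$, the curve $\cC_0$ maps to $\tot(\cE|_\cZ)$ and $p$ vanishes at all of its markings. The value of $e$ at a node is not seen by $\cC_l$, and $p_l$ is not seen by $\cC_0$. Only the map $x$ from the nodal gerbe to $\cZ$ is shared. Hence the base, the moduli stack, the obstruction theory and the cosection are obtained from those of $\cR\times\prod_l\cA_{|J_l|,d_l}$ by base change along $\op{diag}$. The bases of the factors are flat over the relevant copies of $\bar I\cZ$, so $\op{diag}^!$ preserves their fundamental classes. The formula follows from (L1) and (L2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Multiply \eqref{e:int} by $Q^d/n!$ and sum over $(n,d)$. At $\epsilon=1$, Proposition~\ref{p:one} gives the left side of the theorem for $\alpha=\tau_+a$ and $\beta=\tau_+b$.

At $\epsilon=0$ we use \eqref{e:zero}, Proposition~\ref{p:split} and Lemma~\ref{l:R}. The markings $x_1,x_2$ lie on $\cC_0$, so $\psi_1,\psi_2$ are the cotangent classes of $\Mbar_{0,m+2}(\cZ,d_0)$. After summing over the sets $J_l$, the degrees $d_l$ and the orders $b_l$, each tooth contributes the insertion $\Theta^{-1}\hat f(\bt)$. The total is
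\[
\sum_{m,d_0}\frac{Q^{d_0}}{m!}\int_{[\Mbar_{0,m+2}(\cZ,d_0)]^\vir}(-1)^{\chi(g^*\cE)}ev_1^*(a)\psi_1^{a_1}ev_2^*(b)\psi_2^{a_2}\prod_{l=3}^{m+2}ev_l^*(\Theta^{-1}\hat f).
\]
Riemann--Roch for twisted curves \cite[Theorem 7.2.1]{AGV} gives
\[
(-1)^{\chi(g^*\cE)}=(-1)^re^{-\pi\ii c_1(\cE)\cdot d_0}\prod_{l=1}^{m+2}e^{\pi\ii\age_{\gamma_l}(\cE)},
\]
where $\gamma_l$ is the sector of the $l$th marking. The last product applies $\Theta$ to each insertion, and we obtain the right side.
\end{proof}

\section{Quantum Serre duality}\label{s:qsd}

We now deduce the theorems of the introduction. The first step is to express the change of variables through ordinary invariants of $\cU$. Let $\tau:=\Delta^{-1}(1)$. By Lemma~\ref{l:thom} it is the image under $\phi_1$ of the class $[\cX]$ of the zero section. Put $\alpha=\tau$ and $a_1=a_2=0$ in Theorem~\ref{t:two}. The string equation on $\cZ$ and \eqref{e:pair} give
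\begin{equation}\label{e:mirror}
\br{\Delta^{-1}\hat f(\bt),\beta}^{\cU,W}=\bbr{\tau,\beta}^{\cU,W}(\bt)\qquad\text{for all }\beta .
\end{equation}
This determines $\hat f$ without reference to \eqref{e:fhat}.

\begin{defi}
Let $\bar f(\bt):=\hat f(\bt)-\pi\ii\,c_1(\cE)$.
\end{defi}

The constant shift is interpreted through the divisor equation. In the setting of \cite{Sh}, formula \eqref{e:mirror} gives the change of variables used there.

\subsection{Duality with a superpotential}

\begin{theo}\label{t:W}
The map $\bar\Delta$ identifies $QDM(\cU,W)$ with $\bar f^*QDM(\cZ)$, and
\begin{equation}\label{e:L}
\Delta\circ L^{\cU,W}(\bt,z)=L^\cZ(\bar f(\bt),z)\circ e^{-\pi\ii c_1(\cE)/z}\circ\Delta .
\end{equation}
For $G\in D(\cZ)$, and for $F\in D(\cU)$ supported on $\cX$, we have
\[
\bar\Delta\,\bs^{\cU,W}(\Phi G)=\bar f^*\bs^\cZ(G),\qquad \bar\Delta\,\bs^{\cU,W}(F)=\bar f^*\bs^\cZ(j^*\pi_*F).
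\]
\end{theo}
\begin{proof}
Let $\xi=-\pi\ii c_1(\cE)$. By the divisor equation, multiplying the degree $d$ invariants of $\cZ$ by $e^{\xi\cdot d}$ turns $\bullet_\bt$ into $\bullet_{\bt+\xi}$, and $L^\cZ(\bt,z)$ into $L^\cZ(\bt+\xi,z)e^{\xi/z}$. So Theorem~\ref{t:two} and \eqref{e:pair} give \eqref{e:L}. Differentiating Theorem~\ref{t:two} gives
\begin{equation}\label{e:prod}
\Delta(T\bullet_\bt\alpha)=(\partial_T\bar f)\bullet_{\bar f(\bt)}\Delta\alpha .
\end{equation}
This identifies the connections in the $\bt$ directions.

For the $z$ direction, apply the dimension axiom and the divisor equation to \eqref{e:mirror}. Since $\rho(\cU)|_\cZ=\rho(\cZ)$, they give
\[
\partial_{\mathfrak E}\bar f=\rho(\cZ)+(1-\Gr)\bar f .
\]
The right side is the Euler field of $\cZ$ at $\bar f$. By \eqref{e:prod}, $\Delta$ intertwines the two operators $\mathfrak E\bullet$. Finally $\Delta\Gr=(\Gr+r)\Delta$, and the shift by $r$ is absorbed by the factor $z^r$ in $\bar\Delta$. The pairings $S$ agree by \eqref{e:pair}, because $\dim\cU=\dim\cZ+2r$ and sesquilinearity contributes a further $(-1)^r$.

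We turn to the flat sections. By Lemma~\ref{l:thom}, Chern characters in $\HCR(\cU,W)$ can be computed on $\cY$. Work over $\cZ_\gamma$, and let $\theta$ run over the Chern roots of the bundles $\cE_{\gamma,f}$. Riemann--Roch with supports for the embedding $k$, which has normal bundle $\cE$, and Lemma~\ref{l:thom} give
\begin{equation}\label{e:ch}
\ch(\Phi G)=\tau_+\cdot\ch(G)\prod_{f=0}\frac{e^\theta-1}{\theta}\prod_{f>0}\big(1-e^{2\pi\ii f+\theta}\big).
\end{equation}
Apply $(2\pi\ii)^{\deg_0/2}I^*$, and distribute the factor $(2\pi\ii)^{r_\gamma}$ coming from $\tau_+$ over the first product. Then multiply by $\hat\Gamma_\cU$, which restricts to $\hat\Gamma_\cZ\hat\Gamma(\cE)\hat\Gamma(\cE^\vee)$. A root $\theta$ contributes
\[
\Gamma(1+\theta)\Gamma(1-\theta)\frac{e^{2\pi\ii\theta}-1}{\theta}
\quad\text{or}\quad
\Gamma(1-f+\theta)\Gamma(f-\theta)\big(1-e^{2\pi\ii(\theta-f)}\big),
\]
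according as $f=0$ or $f>0$. By the reflection formula, both equal $2\pi\ii\,e^{\pi\ii(\theta-f)}$. The phases $e^{-\pi\ii f}$ cancel against $\Theta$, and so
\begin{multline*}
\Delta\Big(\hat\Gamma_\cU\cup(2\pi\ii)^{\deg_0/2}I^*\ch(\Phi G)\Big)\\
=(2\pi\ii)^re^{\pi\ii c_1(\cE)}\,\hat\Gamma_\cZ\cup(2\pi\ii)^{\deg_0/2}I^*\ch(G).
\end{multline*}
Now use \eqref{e:L} together with the identities
\[
\Delta z^{-\Gr}=z^{-r}z^{-\Gr}\Delta,\qquad z^{-\Gr}e^{\pi\ii c_1(\cE)}=e^{\pi\ii c_1(\cE)/z}z^{-\Gr}.
\]
We find $\Delta\,\bs^{\cU,W}(\Phi G)=(2\pi\ii z)^{-r}\bar f^*\bs^\cZ(G)$, as claimed.

By d\'evissage, the last formula of the theorem need only be checked for $F=i_*G'$ with $G'\in D(\cX)$. The Koszul resolution of the zero section and Lemma~\ref{l:thom} show that $\ch(i_*G')$ is given by \eqref{e:ch} with $G=j^*G'$.
\end{proof}

\subsection{Narrow duality}

\begin{coro}\label{c:amb}
Let $\cU=\cY$. Then $\bar f$ takes values in $\Hamb(\cZ)$, and the connection of $\bar f^*QDM(\cZ)$ preserves $\Hamb(\cZ)$. The quotient of this submodule by the radical of its pairing is isomorphic to $QDM_\nar(\cY)$. For $F$ supported on $\cX$, the section $\bs^\cY(F)$ corresponds to $\bar f^*\bs^\cZ(j^*\pi_*F)$.
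\end{coro}
\begin{proof}
As $\tau\in\im\phi_1$, Lemma~\ref{l:adj} and symmetry show that \eqref{e:mirror} vanishes for $\beta\in\ker\phi_2$. So $\hat f$ lies in $\Delta(\im\phi_1)=\Hamb(\cZ)$. The remaining statements combine Theorem~\ref{t:W} with Propositions~\ref{p:state} and~\ref{p:phi} and with \eqref{e:sphi}.
\end{proof}

For $\cU=\bY$ we use $\phi_2$ to identify $\HCR(\bY,W)$ with $\Hnar(\bY)$. Then $\tau=[\cX]$.

\begin{theo}\label{t:nar}
For every $(\cX,\cE,s)$, the map $\bar\Delta$ identifies $QDM_\nar(\bY)$ with $\bar f^*QDM(\cZ)$. It sends $\bs^\bY(\Phi G)$ to $\bar f^*\bs^\cZ(G)$, and it sends $\bs^\bY(F)$ to $\bar f^*\bs^\cZ(j^*\pi_*F)$ for $F$ supported on $\cX$. It maps one integral structure onto the other.
\end{theo}
\begin{proof}
All but the last statement follow from Theorem~\ref{t:W}, Propositions~\ref{p:state} and~\ref{p:phi}, and \eqref{e:sphi}. The complexes $\Phi(G)$ have proper support. It remains to show that every complex with proper support has the Chern character of some $\Phi(G)$.

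By d\'evissage it suffices to treat coherent sheaves on a fiber $W^{-1}(c)$. The complement of $\cP$ in this fiber is a projective bundle over an open substack of $\cX$, and $\cP$ is a projective bundle over $\cZ$. By the localization sequence and the projective bundle formula, the Grothendieck group of the fiber is generated by two kinds of classes. The first are restrictions of complexes on $\bY$. Their pushforwards have zero Chern character, since $\cO_{W^{-1}(c)}$ is the cone of $W-c:\cO\to\cO$. The second, which occur for $c=0$, are the classes $k_*\pi^*G\otimes\cO(l)$ with $G\in D(\cZ)$. The bundle $\cO(1)$ is trivial on $\cY$, so by Lemma~\ref{l:thom} their Chern characters do not depend on $l$. For $l=0$ they lie in the image of $\Phi$.
\end{proof}

\begin{rema}
A classical case provides a check on the signs and on the action on primitive classes. Let $\cZ\subset\PP^3$ be a cubic surface with hyperplane class $H$, and take $\cU=\cY$. Since $\br{H^3}^\cY_{0,1,1}=2$, formula \eqref{e:mirror} gives $\hat f(tH)=tH-6Qe^t$. The spaces of nonconstant stable maps to $\cY$ are compact, so they contribute nothing to $H\bullet\alpha$ when $\phi_2\alpha=0$. Hence \eqref{e:prod} says that $(H+6q)\bullet a=0$ for primitive $a\in H^2(\cZ)$, where $q=-Qe^t$ is the quantum parameter of $\cZ$. This is the known eigenvalue $-6q$.
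\end{rema}

\subsection{The change of variables}
By Corollary~\ref{c:amb}, the theory of $\cY$ reaches only ambient parameters. The lines in the fibers of $\cP\to\cZ$ remove this restriction for $\bY$.

\begin{theo}\label{t:dom}
Let $\cU=\bY$ and restrict $\bt$ to $\Hnar(\bY)$. The Jacobian of $\bar f$ at $\bt=0$ is invertible over the fraction field of $\Lambda$. The invariants of $\bY$ with narrow insertions determine all genus zero Gromov--Witten invariants of $\cZ$.
\end{theo}
\begin{proof}
Put $\kappa:=\Delta([\cX]\bullet_\bt[\cX])$. Taking $\alpha=[\cX]$ in \eqref{e:prod} gives $\partial_T\bar f=\Delta(T\bullet_\bt[\cX])$. In particular $\kappa=\partial_{[\cX]}\bar f$. If $T$ is narrow, then commutativity and a second use of \eqref{e:prod} give
\begin{equation}\label{e:jac}
\partial_T\bar f=\Delta([\cX]\bullet_\bt T)=\kappa\bullet_{\bar f(\bt)}\Delta T .
\end{equation}
Set $\bt=0$ and discard all $Q^d$ with $\pi_*d\ne0$. We claim that on each connected component $\cZ'$ of $\cZ$,
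\begin{equation}\label{e:kappa}
\kappa\equiv e(\cE^\vee)\pm Q^\ell ,
\end{equation}
where $\ell$ is the class of a line in a fiber of $\cP$ over $\cZ'$.

The term of degree zero is $[\cX]|_\cZ=e(\cE^\vee)$. The other terms count curves in the fibers of $\bY\to\cX\times\Aff$, with two of their three markings untwisted. Such a curve maps representably to the classifying stack of a finite group. It has genus zero and at most one twisted marking, so it has no stacky points at all. Thus $\kappa$ lies in the untwisted sector, and the degree $l$ of $\cO(1)$ on the curve is a positive integer. The class $\rho(\bY)$ has degree $rl$ on the curve, so the contribution to $\kappa$ has cohomological degree $2r(1-l)$. Only $l=1$ occurs, and it contributes a constant on $\cZ'$.

Up to sign, this constant counts three-pointed lines which meet $\mathsf T_+$, the normal slice of $\mathsf T_-$ at a point $x_0\in\cZ'$, and $\cX$. The first two conditions force the line to lie over $x_0$, with its first two markings at $p=0$. We may therefore compute in a chart around $x_0$ on which $\cE$ is trivial. There we move $\cX$ to $\{p=\zeta\}$, for a constant $\zeta\ne0$. The only solution is the line through $0$ and $\zeta$, with the first two markings on a contracted component.

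Near this solution the moduli space is smooth of the expected dimension. It has coordinates $x,p_1,p_3,\mu$ subject to $\br{p_3-p_1,s(x)}=0$, and the second marking maps to $p_2=p_1+\mu(p_3-p_1)$. The incidence conditions are $p_1=\bar s$, $p_2=-\bar s$ and $p_3=\zeta$, with $x$ in the slice. A tangent vector satisfying the linearized equations has
\[
\br{\zeta,\dot s}=0,\qquad 2\dot{\bar s}=-\dot\mu\,\zeta .
\]
Pairing the second equation with $\dot s$ gives $\dot s=0$. Then $\dot\mu=0$, and the vector vanishes. The intersection is transverse, and \eqref{e:kappa} follows.

Every nonconstant curve in $\cZ$ has $\pi_*d\neq0$. In our quotient of $\Lambda$, quantum multiplication by an untwisted class is therefore the cup product. On $\HCR(\cZ')$, the operator in \eqref{e:jac} is thus $\pm Q^\ell$ plus a nilpotent operator. Its determinant is nonzero in the quotient, and hence in $\Lambda$.

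It follows that substitution of $\hat f$ is injective on power series over $\Lambda$ in the coordinates of $\HCR(\cZ)$. Indeed, translation by $\hat f(0)$ is an automorphism. After this translation, the lowest order term of a series undergoes a linear substitution which is invertible over the fraction field. So Theorem~\ref{t:two} determines the two-point functions of $\cZ$ as series on all of $\HCR(\cZ)$. The topological recursion relations then give all genus zero descendent invariants. Finally, the divisor equation on $\cZ$ separates the classes in $H_2(\cZ,\QQ)$ that have the same image in $\bY$.
\end{proof}

\section{Appendix: Localized virtual classes}\label{s:app}

We record the form of cosection localization used in \S~\ref{s:scaled}. The constructions are due to Kiem--Li \cite{KL} and Chang--Li \cite{CL}; see \cite{CJW} for moduli of sections over twisted curves.

\subsection{The localized Gysin map}
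Let $F$ be a vector bundle on a separated Deligne--Mumford stack of finite type, and let $\sigma:F\to\cO$ be a homomorphism with zero locus $D$. A Hermitian metric turns $\sigma$ into a continuous section $\bar\sigma$ of $F$, with $\sigma(\bar\sigma)=|\sigma|^2$. Let $\xi$ be the tautological section on the total space of $F$. On $\{\sigma(\xi)=0\}$, the section $\xi-\bar\sigma$ vanishes only on the copy of $D$ in the zero section. For a cycle $C$ in $\{\sigma(\xi)=0\}$ put
\begin{equation}\label{e:gysin}
0^!_\sigma[C]:=(\xi-\bar\sigma)^*\op{Th}(F)\cap[C]\in H^{\mathrm{BM}}_*(D).
\end{equation}
This does not change if the metric is changed or $\sigma$ is multiplied by a nonzero constant.

The class \eqref{e:gysin} is the homology class of the localized Gysin map of \cite{KL}; compare the appendix of that paper. To see this, note that both constructions commute with proper pushforward and agree when $\sigma=0$. After blowing up, we may assume that $\sigma$ has image $\cO(-D')$ for a Cartier divisor $D'$, and that $C$ lies in the kernel subbundle $F'$. Splitting off $F'$ orthogonally shows that \eqref{e:gysin} is $-D'\cdot0^!_{F'}[C]$, which is the definition in \cite{KL}.

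\subsection{Moduli of sections}\label{ss:sections}
Let $\fB$ be a pure-dimensional algebraic stack of finite type with affine stabilizers. Suppose we are given
\begin{itemize}
\item a family $\varpi:\cC\to\fB$ of twisted curves, possibly disconnected, and a union $\Sigma$ of marked gerbes;
\item a smooth Deligne--Mumford morphism $\cV\to\cC$ and a morphism $w:\cV\to\omega_\cC(\Sigma)$ over $\cC$;
\item a section $\varphi_\Sigma$ of $\cV$ over $\Sigma$ such that the residues of $w(\varphi_\Sigma)$ sum to zero.
\end{itemize}
Let $\cM$ be an open substack of the stack of sections $\varphi$ that extend $\varphi_\Sigma$. Assume that $\cM$ is separated, Deligne--Mumford and of finite type. Put $T=\varphi^*T_{\cV/\cC}$. Then $\cM\to\fB$ has a perfect obstruction theory dual to $R\varpi_*T(-\Sigma)$.

In our applications the coarse curve is projective over $\cM$, and $\cC$ maps fiberwise representably to $\cX$, which is a quotient stack \cite[Theorem 4.4]{Kr}. So $R\varpi_*T(-\Sigma)$ has a global resolution $[F_0\to F_1]$ by vector bundles. Let $C\subset F_1$ be the cone of Behrend and Fantechi \cite{BF}. Define the cosection
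\[
\sigma:F_1\to R^1\varpi_*T(-\Sigma)\xrightarrow{dw}R^1\varpi_*\omega_\cC\xrightarrow{\op{tr}}\cO .
\]
By Serre duality its zero locus $D$, the \emph{degeneracy locus}, consists of the sections along which the vertical differential $dw$ vanishes.

\begin{lemma}
The cosection vanishes on the relative intrinsic normal sheaf, and hence on $C$.
\end{lemma}
\begin{proof}
The normal sheaf is embedded by the universal obstruction class \cite[\S4]{BF}. So we must show that $\sigma$ kills the obstruction to extending $\varphi$ across a square-zero extension of affine $\fB$-schemes. Choose local extensions $\varphi_\alpha$ which equal $\varphi_\Sigma$ on $\Sigma$. The obstruction is the cocycle $\varphi_\alpha-\varphi_\beta$, and $dw$ sends it to $w(\varphi_\alpha)-w(\varphi_\beta)$. Up to sign, the trace of this cocycle is the sum of the residues of the logarithmic forms $w(\varphi_\alpha)$. That sum is zero by hypothesis.
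\end{proof}

We define $[\cM]_\loc:=0^!_\sigma[C]$. It has the following properties.

\medskip
\noindent(L1) \emph{Base change.} The assignment $[\fB']\mapsto[\cM\times_\fB\fB']_\loc$ commutes with finite pushforward and with Gysin maps of regular local immersions. Indeed, specialization to the normal cone has these properties, by the proofs of \cite[Theorems 4.1 and 4.3]{Ma}. The identities there hold in the Chow group of the base change of $C$, and we cap them with the class in \eqref{e:gysin}. In particular, if $\fB$ is flat over $\Aff$ and $D$ is proper over $\Aff$, then integrals over the fibers are constant.

\medskip
\noindent(L2) \emph{Products.} We have $[\cM\times\cM']_\loc=[\cM]_\loc\times[\cM']_\loc$, because cones and Thom classes are multiplicative.

\medskip
\noindent(L3) \emph{Separating a node.} Suppose that $\cC$ is glued from a family $\cC'$ along two marked gerbes. Let $\fB'\to\fB$ be the smooth morphism parametrizing the value of $\varphi$ on the nodal gerbe. Then $\cM$ is also a stack of sections over $\cC'\to\fB'$, with both gerbes added to $\Sigma$, and the two localized classes agree. To see this, choose the resolution so that $F_0\to T_{\fB'/\fB}$ is a surjection, with kernel $F_0'$. Then $[F_0'\to F_1]$ resolves the new complex, and $C$ and $\sigma$ are unchanged.

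\medskip
\noindent(L4) \emph{Functoriality.} Suppose that $\fB$ is smooth. By the lemma, $\sigma$ descends to the absolute obstruction sheaf of $\cM$. Let $h:\cM\to\cM'$ be a virtually smooth morphism of Deligne--Mumford stacks. This means that the perfect obstruction theories of $\cM$ and $\cM'$ fit into a compatible triangle with one for $h$. Let $\varsigma$ be the cosection induced by $\sigma$ on the obstruction sheaf of $h$. Define $h^!_\varsigma[V]$ by applying $0^!_\varsigma$ to the normal cone of $\cM\times_{\cM'}V\to V$. The pullback formula of Chang, Kiem and Li \cite[\S2.2]{CKL} states that
\[
h^!_\varsigma[\cM']^\vir=[\cM]_\loc
\]
on the zero locus of $\varsigma$, which contains $D$. In Proposition~\ref{p:one} and Lemma~\ref{l:R}, the map $h$ is the truncation of a quasi-smooth morphism of derived stacks of sections, and this supplies the compatible triangle.

\end{document}
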